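\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\tr{\operatorname{tr}}
\def\sign{\operatorname{sign}}
\def\SL{\operatorname{SL}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title[Concordance and boundary concordance]{Concordant boundary links need not be boundary concordant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every odd dimension there are boundary links which are concordant but not boundary concordant. In $S^3$ we find infinitely many smoothly concordant two--component boundary links such that a locally flat cobordism between two of them, of genus below a prescribed bound, never has a group which maps onto a non--abelian free group. This solves a problem stated by J.~Levine and by D.~Sheiham.
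\end{abstract}

\maketitle

\section{Introduction}

An \emph{$m$--component $n$--link} is an ordered collection $L=L_1\sqcup\dots\sqcup L_m$ of disjoint oriented $n$--spheres, smoothly embedded in $S^{n+2}$. A smooth (respectively topological) \emph{concordance} from $L$ to $L'$ consists of disjoint smooth (respectively locally flat) oriented copies $C_1,\dots,C_m$ of $S^n\times[0,1]$ in $S^{n+2}\times[0,1]$, with $C_i$ running from $L_i\times\{0\}$ to $L_i'\times\{1\}$. For $n=1$ we also consider \emph{cobordisms}, in which $C_i$ may be any connected oriented surface from $L_i$ to $L_i'$. The \emph{genus} of $C$ is the sum of the genera of the $C_i$, and the \emph{group} of $C$ is the fundamental group of its complement.

A link is a \emph{boundary link} if its components bound disjoint connected Seifert manifolds. A concordance between boundary links is a \emph{boundary concordance} if, for some choice of such Seifert manifolds $V_i$ and $V_i'$ at the two ends, the closed manifolds $V_i\cup C_i\cup V_i'$ bound disjoint oriented hypersurfaces. Write $B(n,m)$ for the set of boundary links up to smooth boundary concordance, and $C(n,m)$ for the set of all links up to smooth concordance. For $n\geq 2$ the set $B(n,m)$ has a purely algebraic description, by work of Cappell and Shaneson \cite{CS80}, Ko \cite{Ko87} and Sheiham \cite{Sh03}. What this tells us about link concordance depends on the forgetful map
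\[ B(n,m)\to C(n,m).\]
The basic result on this map is due to Cochran and Orr \cite{CO93}.

\begin{theorem}
If $n$ is odd and $m\geq 2$, then $B(n,m)\to C(n,m)$ is not surjective.
\end{theorem}

Sheiham \cite[Chapter~1]{Sh03} records the injectivity of this map as an open problem, and Levine \cite{Le07} calls it a major problem to decide whether the two relations really differ. The available evidence pointed towards injectivity: Levine \cite{Le07} and Harvey \cite{Ha08} showed that large families of signature invariants of boundary concordance give invariants of ordinary concordance.

Friedl and Powell \cite{FP14} used the Euler characteristic of twisted homology to bound the genus of a cobordism, one end of which bounds disjoint surfaces. In this paper we place the disjointness hypothesis on the cobordism itself. We obtain genus bounds which can be large even when the two ends are concordant.

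We work with a very weak form of the hypothesis. Say that a two--component concordance or cobordism \emph{has a free quotient} if its group maps onto a non--abelian free group. By the Pontryagin--Thom construction, every boundary concordance has a free quotient. This remains true if one allows disconnected Seifert manifolds, and it also holds for the homology boundary link concordances of \cite{CO94}.

\begin{maintheorem}\label{mainthm}
Let $n\geq 1$ be odd. There are two--component boundary links $K_0,K_1,K_2,\dots$ in $S^{n+2}$, all smoothly concordant to one another, such that for $i\neq j$ no topological concordance between $K_i$ and $K_j$ has a free quotient.

If $n=1$ and $g_0\geq 1$ is given, then the links can be chosen so that, for $i\neq j$, every topological cobordism between $K_i$ and $K_j$ which has a free quotient has genus at least $g_0$.
\end{maintheorem}

A boundary concordance restricts to a boundary concordance of sublinks, so adding split unknots gives examples for every $m\geq 2$. On the other hand, the two relations agree for knots, and $B(n,m)$ has one element if $n$ is even (see \cite{CS80} and \cite[Chapter~1]{Sh03}). The injectivity problem is therefore settled in all cases:

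\begin{corollary}
The map $B(n,m)\to C(n,m)$ is injective if and only if $n$ is even or $m=1$.
\end{corollary}

Our second theorem shows that injectivity fails over a large part of the image. A two--component boundary link $L$ of odd dimension has a twisted signature $\rho_L(A,B)\in\R$ for each pair $A,B\in U(k)$; see Section~\ref{sec:rho}. We say that the signatures of $L$ \emph{split} if there are functions $f,h\colon S^1\to\R$ such that, for all $k$ and almost all $(A,B)$,
\[ \rho_L(A,B)=\sum_{i=1}^k f(a_i)+\sum_{i=1}^k h(b_i),\]
where $a_i$ and $b_i$ are the eigenvalues of $A$ and $B$. This is how the signatures of a split link behave.

\begin{theorem}\label{thm:everywhere}
Let $L$ be an odd--dimensional boundary link with a two--component sublink whose signatures do not split. Then the smooth concordance class of $L$ contains infinitely many boundary links, no two of which are topologically boundary concordant.
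\end{theorem}

The idea is that a band sum with an unknot can replace the free quotient of a boundary link group by a strictly larger free group. This reparametrises the signature function. Our technical result, Theorem~\ref{thm:technical}, shows that a cobordism of small genus with a free quotient would force two such reparametrisations to have a common refinement. Evaluating traces in $\SL_2(\Z)$ turns this into a cubic equation, which we show has no large integer solutions.

\section{Proof of the main theorem}

\subsection{Preliminaries on boundary links}

We write $Y_L$ for the exterior of a link $L$, and $X_C$ for the exterior of a concordance or cobordism $C$. Their fundamental groups are $\pi_L$ and $\pi_C$. Locally flat submanifolds of codimension two have normal bundles \cite{KS75,FQ90}, so $X_C$ is a compact manifold. By Alexander duality $H_1(Y_L;\Z)$ and $H_1(X_C;\Z)$ are free abelian on the meridians. We suppress base paths, so restrictions of homomorphisms are understood up to conjugation.

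Let $F_m$ be the free group on $x_1,\dots,x_m$. We abbreviate $F:=F_2$, $x:=x_1$ and $y:=x_2$. An \emph{$F$--structure} on $L$ is a homomorphism $\theta\colon\pi_L\to F_m$ which sends some choice of meridians $\mu_1,\dots,\mu_m$ to $x_1,\dots,x_m$. A link is a boundary link if and only if it has an $F$--structure \cite{Sm66,Gu72}. A boundary concordance $C$ gives a homomorphism $\pi_C\to F_m$ which restricts to an $F$--structure at each end.

\begin{lemma}\label{lem:factor}
Let $\theta$ be an $F$--structure on $L$. Every homomorphism from $\pi_L$ to a free group factors through $\theta$. If $m=2$, then $\theta$ is unique up to conjugation.
\end{lemma}

\begin{proof}
The map $\theta$ is an isomorphism on $H_1$, and $H_2(F_m;\Z)=0$. By Stallings' theorem \cite{St65} it induces isomorphisms of all lower central quotients. So $\ker\theta$ lies in every term of the lower central series of $\pi_L$. Free groups are residually nilpotent, which gives the first statement. It follows that two $F$--structures differ by an automorphism of $F_m$ which is the identity on $H_1$. For $m=2$ such an automorphism is inner, by a theorem of Nielsen.
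\end{proof}

For $w\in F_m$, let $\psi_w$ be the endomorphism of $F_m$ given by
\[ \psi_w(x_2)=wx_2w^{-1},\qquad \psi_w(x_i)=x_i \quad (i\neq 2).\]
The word $w$ may involve $x_2$, so in general $\psi_w$ is not surjective.

\begin{lemma}\label{lem:band}
Let $\theta$ be an $F$--structure on $L$, and let $\psi$ be a composite of endomorphisms of the form $\psi_w$. Then there are a boundary link $L^\psi$, a smooth concordance $C$ from $L$ to $L^\psi$, and a homomorphism $\Theta\colon\pi_C\to F_m$ which restricts to $\psi\circ\theta$ on $\pi_L$ and to an $F$--structure on $L^\psi$.
\end{lemma}

\begin{proof}
Suppose first that $\psi=\psi_w$. Choose meridians $\mu_i$ with $\theta(\mu_i)=x_i$. Let $O$ be an unknot split from $L$, with meridian $\nu$, so that the group of $L\sqcup O$ is $\pi_L*\langle\nu\rangle$. In this group put
\[ \widetilde w:=w(\mu_1,\nu,\mu_3,\dots,\mu_m).\]
Join $L_2$ to $O$ by an embedded arc which, completed by the base paths of $\mu_2$ and $\nu$, represents $\widetilde w$. Let $L^\psi$ be obtained by an oriented band sum (for $n>1$, an ambient connected sum) along this arc. The birth of $O$, followed by the band, is a smooth concordance $C$ from $L$ to $L^\psi$.

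The exterior $X_C$ is built from $Y_L\times[0,1]$ with one $1$--handle for the birth and one $2$--handle for the band, and
\[ \pi_C=\langle\, \pi_L,\nu \mid \mu_2=\widetilde w\,\nu\,\widetilde w^{-1}\rangle.\]
Define $\Theta$ to be $\psi_w\circ\theta$ on $\pi_L$, and set $\Theta(\nu)=x_2$. Then $\Theta(\widetilde w)=w$, and both sides of the relation are sent to $wx_2w^{-1}$. So $\Theta$ is well defined.

Seen from the other end, the two handles have indices $n+1$ and $n+2$. These are at least two, so $\pi_{L^\psi}\to\pi_C$ is surjective. Hence every conjugate of $\mu_i$ in $\pi_C$ is the image of an $i$--th meridian of $L^\psi$. In particular $L^\psi$ has meridians which map to $\mu_1,\nu,\mu_3,\dots,\mu_m$, and $\Theta$ sends these to $x_1,\dots,x_m$. Thus $\Theta$ restricts to an $F$--structure, and $L^\psi$ is a boundary link.

Now suppose that $\psi=\psi_w\circ\psi'$, and that $(C',\Theta')$ has been constructed for $\psi'$. Apply the first case to $L^{\psi'}$ to obtain $(C'',\Theta'')$. The homomorphisms $\psi_w\circ\Theta'$ and $\Theta''$ agree on the group of $L^{\psi'}$. By van Kampen's theorem they define the required homomorphism for the stacked concordance $C'\cup C''$.
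\end{proof}

\subsection{Preliminaries on traces}

For $A,B\in\SL_2(\C)$ we write
\[ X=\tr A,\quad Y=\tr B,\quad Z=\tr AB,\quad p=XY,\quad r=X^2+Y^2-4.\]
We use the classical identities
\[ \kappa:=\tr(ABA^{-1}B^{-1})-2=-\det(AB-BA)=Z^2-pZ+r,\]
and the fact that $\kappa=0$ if and only if $A$ and $B$ have a common eigenvector. By the Cayley--Hamilton theorem, the traceless part of $A^a$ is $u_a(X)$ times the traceless part of $A$, for a polynomial $u_a$. We will need $u_{1}=1$, $u_{-1}=-1$ and $u_3(X)=X^2-1$.

\begin{lemma}\label{lem:trace}
Let $B'=(B^bA^a)B(B^bA^a)^{-1}$, where $a,b\in\Z$. Then
\[ \tr AB'=Z+u_a(X)\,u_b(Y)\,\kappa\,\tr(A^aB^b).\]
\end{lemma}

\begin{proof}
If $ab=0$ both sides equal $Z$. If $a=b=1$, then $AB'=(AB)^2(BA)^{-1}$. As $(AB)^2=Z\cdot AB-I$, its trace is $Z(\kappa+2)-Z=Z+\kappa Z$.

In general put $u=u_a(X)u_b(Y)$. Passing from $(A,B)$ to $(A^a,B^b)$ multiplies $AB-BA$ by $u$, and so multiplies $\kappa$ by $u^2$. The case already treated, applied to $(A^a,B^b)$, gives
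\[ \tr\big(A^a((B')^b-B^b)\big)=u^2\kappa\tr(A^aB^b).\]
We have $(B')^b-B^b=u_b(Y)(B'-B)$, and this matrix is traceless. So the left hand side equals $u\,(\tr AB'-Z)$. This proves the formula where $u\neq0$, and hence everywhere by continuity.
\end{proof}

We now fix the endomorphisms of $F$ which will define our links:
\[ \psi_+:=\psi_{yx},\qquad \psi_-:=\psi_{yx^{-1}},\qquad \psi_*:=\psi_{y^3x^3},\]
\[ \gamma_j:=\psi_*\circ\psi_-\circ\psi_+^{\,j}\qquad (j\geq 0).\]
Let $\alpha\colon F\to\SL_2(\C)$ send $x,y$ to $A,B$. Replacing $\alpha$ by $\alpha\psi_w$ does not change $X$ or $Y$. By Lemma~\ref{lem:trace}, and since $\tr A^{-1}B=p-Z$, replacing $\alpha$ by $\alpha\psi_\pm$ changes $Z$ to $P_\pm(Z)$, where
\begin{align*}
P_+(Z)&=Z+(Z^2-pZ+r)Z,\\
P_-(Z)&=Z+(Z^2-pZ+r)(Z-p).
\end{align*}
Writing $P_+^{\,j}$ for the $j$--th iterate, we obtain
\begin{equation}\label{eq:iterate}
\tr\alpha\gamma_j(xy)=P_+^{\,j}\big(P_-(\tr\alpha\psi_*(xy))\big).
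\end{equation}

Let $\Gamma\subset\SL_2(\Z)$ be Sanov's group, which is freely generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
Its elements are congruent to $I$ modulo $2$, and their traces are congruent to $2$ modulo $4$.

\begin{lemma}\label{lem:arithmetic}
Let $\alpha,\alpha'\colon F\to\Gamma$ be homomorphisms with non--abelian images, such that $\tr\alpha(x)=\tr\alpha'(x)$ and $\tr\alpha(y)=\tr\alpha'(y)$. If $i\neq j$, then
\[ \tr\alpha\gamma_i(xy)\neq\tr\alpha'\gamma_j(xy).\]
\end{lemma}

\begin{proof}
The integers $X,Y,p,r$ are the same for $\alpha$ and $\alpha'$. Since $|X|,|Y|\geq2$ and $p^2-4r=(X^2-4)(Y^2-4)$, we have
\[ |p|\geq4\quad\mbox{and}\quad 4\leq r\leq p^2/4.\]
Call an integer \emph{large} if its absolute value is at least $p^2$. We prove three claims.

\emph{Claim 1. The traces of $\alpha\psi_*(xy)$ and $\alpha'\psi_*(xy)$ are large.}
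It suffices to treat $\alpha$. Its image is a non--abelian free group, so it is not solvable, and $\kappa\neq0$. All entries of $AB-BA$ are divisible by $4$, so $|\kappa|\geq16$. From $(Z-p/2)^2=\kappa+p^2/4-r$ we get
\[ |Z|\leq|p|+\sqrt{|\kappa|}\leq \tfrac1{32}\,p^2|\kappa|.\]
Moreover $(X^2-1)(Y^2-1)\geq\frac9{16}p^2$ and $|\tr(A^3B^3)|\geq2$. By Lemma~\ref{lem:trace},
\[ |\tr\alpha\psi_*(xy)|\geq\left(\tfrac98-\tfrac1{32}\right)p^2|\kappa|\geq p^2.\]

\emph{Claim 2. If $T$ is large, then so are $P_+(T)$ and $P_-(T)$.}
Indeed $T$ and $T-p$ have the same sign, and so $T^2-pT+r>0$. Hence $P_\pm(T)-T$ has the same sign as $T$.

\emph{Claim 3. Let $T,T'$ be integers with $T$ large. Then $P_+(T)\neq P_-(T')$, and $P_+(T)=P_+(T')$ only if $T=T'$.}
Put
\[ e=9(r+1)-3p^2,\qquad c=9(r+1)p-2p^3,\qquad G(S)=S^3+eS.\]
Expanding, and using $P_-(T')=p-P_+(p-T')$, we find
\[ 27P_+(T)=G(3T-p)+c,\qquad 27P_-(T')=G(3T'-2p)+27p-c.\]
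Let $S=3T-p$, so that $|S|\geq2p^2$. For every integer $S'$,
\[ G(S)-G(S')=(S-S')(S^2+SS'+S'^2+e).\]
The second factor is at least $\frac34S^2-3p^2\geq 3p^4-3p^2>p^4$. So either $S=S'$ or $|G(S)-G(S')|>p^4$. Taking $S'=3T'-p$ proves the second assertion. If $P_+(T)=P_-(T')$, then $S'=3T'-2p$ satisfies
\[ G(S)-G(S')=27p-2c=p\,(4p^2-18r+9).\]
The right hand side is non--zero, because the bracket is odd. Its absolute value is at most $4|p|^3\leq p^4$. This contradiction proves Claim~3.

Now suppose that the two traces in the lemma are equal, and say $i<j$. By (\ref{eq:iterate}) and Claim~1 there are large integers $T,T'$ with $P_+^{\,i}(P_-(T))=P_+^{\,j}(P_-(T'))$. Claims~2 and~3 allow us to cancel $P_+$ on the left $i$ times. We are left with
\[ P_-(T)=P_+(T''),\qquad\mbox{where } T''=P_+^{\,j-i-1}(P_-(T'))\mbox{ is large}.\]
This contradicts Claim~3.
\end{proof}

\subsection{Preliminaries on twisted signatures}\label{sec:rho}

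From now on $n$ is odd. We write $R_k:=\Hom(F,U(k))=U(k)^2$, a connected real analytic manifold. A statement holds for \emph{generic} $\alpha\in R_k$ if it holds outside a proper closed real analytic subset. It then holds on a dense open set of full measure. The following lemma takes the place of the chain lifting lemma used in \cite{FP14}.

\begin{lemma}\label{lem:generic}
Let $(E,E')$ have the homotopy type of a finite CW pair, and let $\pi_1(E)\to F$ be a homomorphism. Then $\dim H_i(E,E';\C^k_\alpha)$ takes its minimal value for generic $\alpha\in R_k$. In particular, if $H_i(E,E';\C)=0$, then $H_i(E,E';\C^k_\alpha)=0$ for generic $\alpha$.
\end{lemma}

\begin{proof}
The minors of the boundary maps are real analytic functions of $\alpha$, so each boundary map has its maximal rank generically. For the last statement consider the trivial representation.
\end{proof}

For a closed oriented smooth $(n+2)$--manifold $M$ and a unitary representation $\alpha$ of $\pi_1(M)$, let $\rho(M,\alpha)\in\R$ be the Atiyah--Patodi--Singer invariant. It depends only on the conjugacy class of $\alpha$, and it is additive under direct sums. Its use as a function on representation spaces of link groups is due to Levine \cite{Le94}. We need three known facts.

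\begin{enumerate}
\item[(a)] Let $W$ be a compact oriented $(n+3)$--manifold with a homomorphism $\pi_1(W)\to F$, and let $\alpha\in R_k$. Then, with the appropriate sign convention,
\[ \rho(\partial W,\alpha)=\sign_\alpha(W)-k\sign(W).\]
For smooth $W$ this is proved in \cite{APS75}. It extends to topological $W$ with smooth boundary by Novikov additivity, since the smooth and topological oriented bordism groups of $S^1\vee S^1$ agree rationally \cite{KS77,FQ90}.
\item[(b)] The function $\alpha\mapsto\rho(M,\alpha)$ is continuous on each set of $k$--dimensional representations on which the total dimension of $H_*(M;\C^k_\alpha)$ is constant \cite{Le94}.
\item[(c)] Let $M_J$ be the result of surgery on an $n$--knot $J$, with the zero framing if $n=1$. Let $\rho_J(\omega)$ be its invariant for the character which sends the meridian to $\omega\in S^1$. Outside a finite set, $\rho_J$ is, up to sign, the Levine--Tristram signature function of $J$ plus an affine function of $\arg\omega\in(0,2\pi)$. The affine term is zero if $n=1$. See \cite{Le94} and \cite[Section~4]{Fr05}.
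\end{enumerate}

Let $L$ be a two--component boundary link with $F$--structure $\theta$, and let $M_L$ be the result of surgery on $L$, again with zero framings. Then $\theta$ factors through $\pi_1(M_L)$. Indeed for $n=1$ the image of a longitude is null--homologous and commutes with a generator, so it is trivial. We define
\[ \rho_L(\alpha):=\rho(M_L,\alpha\circ\theta),\qquad \alpha\in R_k.\]
By Lemma~\ref{lem:factor} this does not depend on $\theta$.

Let $\Sigma$ be a disc with two holes. We identify $\pi_1(\Sigma)$ with $F$ so that the inner boundary circles represent $x$ and $y$, and the outer circle $\partial_0\Sigma$ represents $xy$. The \emph{parallel} of an $n$--knot $J$ is the link $L$ formed by two untwisted, coherently oriented parallel copies of $J$. Its exterior is $Y_J\cup(S^n\times\Sigma)$. The abelianisation map $Y_J\to\partial_0\Sigma$ and the projection to $\Sigma$ together define an $F$--structure on $L$.

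\begin{lemma}\label{lem:parallel}
Let $L$ be the parallel of $J$, let $\alpha\in R_k$, and let $\omega_1,\dots,\omega_k$ be the eigenvalues of $\alpha(xy)$. Then $\rho_L(\alpha)=\sum_i\rho_J(\omega_i)$.
\end{lemma}

\begin{proof}
Glue $D^{n+1}\times\Sigma$ to $M_J\times[0,1]$, identifying $D^{n+1}\times\partial_0\Sigma$ with the surgery region $D^{n+1}\times S^1$ in $M_J\times\{1\}$. The result is a bordism $V$ over $F$ from $M_J$ to $M_L$, in which the meridian of $J$ maps to $xy$. With any coefficients, $H_*(V,M_J)\cong H_*(\Sigma,\partial_0\Sigma)$ is concentrated in degree one. So the middle dimensional homology of $V$ comes from the boundary, and all signatures of $V$ vanish. Now apply (a) and diagonalise $\alpha(xy)$.
\end{proof}

\begin{lemma}\label{lem:regular}
For a two--component boundary link $L$, let $\Omega_k\subset R_k$ be the set where $H_*(M_L;\C^k_\alpha)$ has total dimension $2k$. Then $\Omega_k$ is open, a generic $\alpha$ lies in $\Omega_k$, and $\rho_L$ is continuous on $\Omega_k$. A direct sum of $k$ elements of $\Omega_1$ lies in $\Omega_k$.
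\end{lemma}

\begin{proof}
The last statement is clear, and continuity follows from (b). The group $H_1(M_L;\C^k_\alpha)$ surjects onto $H_1(F;\C^k_\alpha)$, which has dimension at least $-k\chi(S^1\vee S^1)=k$. By duality $H_{n+1}(M_L;\C^k_\alpha)$ also has dimension at least $k$. So the total dimension is always at least $2k$. By semicontinuity and Lemma~\ref{lem:generic}, it remains to show that $\Omega_1\neq\emptyset$.

Let $E\subset M_L$ be a wedge of two meridians which map to $x$ and $y$. Then $H_i(M_L,E;\C)=0$ for $i\leq n$. For generic $\alpha\in R_1$ it follows that $H_i(E;\C_\alpha)\to H_i(M_L;\C_\alpha)$ is onto for $i\leq n$. If $\alpha$ is non--trivial, then $H_*(E;\C_\alpha)$ is one dimensional and lies in degree one. By duality, $\alpha\in\Omega_1$.
\end{proof}

\subsection{Cobordisms and twisted signatures}

Our technical theorem is the following. For concordances it is a form of Levine's homology bordism invariance of $\rho$ \cite{Le94}. The genus term comes from the Euler characteristic argument of \cite{FP14}.

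\begin{theorem}\label{thm:technical}
Let $L,L'$ be two--component $n$--links with $F$--structures $\theta,\theta'$. Let $C$ be a topological concordance between them, in which case we put $g=0$, or, if $n=1$, a topological cobordism of genus $g$. Let $\Theta\colon\pi_C\to F$ be an epimorphism which restricts to $\varphi\circ\theta$ and $\varphi'\circ\theta'$, where $\varphi,\varphi'$ are endomorphisms of $F$. Then for generic $\alpha\in R_k$,
\[ |\rho_L(\alpha\varphi)-\rho_{L'}(\alpha\varphi')|\leq4gk.\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm} assuming Theorem \ref{thm:technical}]
If $n=1$, let $J$ be the connected sum of $4g_0$ right handed trefoils. Outside a finite set, $\rho_J$ then takes exactly two values, which differ by $8g_0$. If $n>1$, let $J$ be any $n$--knot whose Levine--Tristram signature function has a jump in $S^1\setminus\{1\}$. Such knots exist by \cite{Le69}; a connected sum of copies makes the underlying sphere standard. In both cases $\rho_J$ is bounded, is continuous outside a finite set, and is not almost everywhere constant.

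Let $L$ be the parallel of $J$, with $F$--structure $\theta$, and put
\[ K_j:=L^{\gamma_j}\qquad(j\geq0).\]
By Lemma~\ref{lem:band} these are boundary links, and all are smoothly concordant to $L$. Suppose that $i\neq j$, and that $C$ is a topological concordance from $K_i$ to $K_j$ or, if $n=1$, a topological cobordism of genus $g<g_0$. We assume that $C$ has a free quotient and derive a contradiction.

\emph{Step 1: a cobordism from $L$ to itself.}
As $H_1(X_C;\Z)=\Z^2$, the free quotient has rank two. So we have an epimorphism $\pi_C\to F$, and it is an isomorphism on $H_1$. By Lemma~\ref{lem:factor}, its restrictions to the ends are the $F$--structures of $K_i$ and $K_j$ followed by endomorphisms $\phi$ and $\phi'$ of $F$. Both are isomorphisms on $H_1$, so both have non--abelian image. The meridians at the two ends of a component of $C$ are conjugate in $\pi_C$. Hence $\phi(x)$ is conjugate to $\phi'(x)$, and $\phi(y)$ is conjugate to $\phi'(y)$.

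Attach the concordances of Lemma~\ref{lem:band} to the two ends of $C$, and compose their homomorphisms with $\phi$ and $\phi'$ respectively. We obtain a concordance or cobordism from $L$ to itself, of the same genus as $C$. Its group has an epimorphism to $F$ which restricts to $\varphi\circ\theta$ and $\varphi'\circ\theta$, where
\[ \varphi=\phi\circ\gamma_i,\qquad\varphi'=\phi'\circ\gamma_j.\]
Put $v=\varphi(xy)$ and $v'=\varphi'(xy)$. These elements have the same non--zero class in $H_1(F;\Z)$.

\emph{Step 2: $\tr\alpha(v)=\tr\alpha(v')$ for every $\alpha\colon F\to\SL_2(\C)$.}
Choose $\ell>0$ such that the Fourier coefficient $\widehat{\rho}_J(\ell)$ is non--zero. Let $\alpha\colon F\to SU(2)$ be so close to the trivial representation that $\alpha(v)$ and $\alpha(v')$ have eigenvalues $e^{\pm\sqrt{-1}\tau}$ and $e^{\pm\sqrt{-1}\tau'}$ with $\tau,\tau'\in[0,\pi/\ell)$. The function
\[ s_\tau(z):=\rho_J\big(ze^{\sqrt{-1}\tau}\big)+\rho_J\big(ze^{-\sqrt{-1}\tau}\big),\qquad z\in S^1,\]
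has $\ell$--th Fourier coefficient $2\cos(\ell\tau)\,\widehat{\rho}_J(\ell)$.

Suppose that $\tau\neq\tau'$. Then $s_\tau\neq s_{\tau'}$ on a set of positive measure. Choose $z$ in this set so that the four points $ze^{\pm\sqrt{-1}\tau}$, $ze^{\pm\sqrt{-1}\tau'}$ avoid the finite exceptional set of $\rho_J$. Choose a character $\xi\colon F\to S^1$ with $\xi(v)=\xi(v')=z$. By Lemma~\ref{lem:parallel} and the continuity of eigenvalues,
\[ \rho_L(\beta\varphi)-\rho_L(\beta\varphi')\neq0\]
for all $\beta$ in a neighbourhood of $\xi\otimes\alpha$ in $R_2$. If $n=1$, this difference is moreover a multiple of $8g_0$. But Theorem~\ref{thm:technical} says that for generic $\beta$ the difference is zero if $n>1$, and has absolute value at most $8g<8g_0$ if $n=1$. This is a contradiction, so $\tau=\tau'$.

Thus the polynomial function $\tr\alpha(v)-\tr\alpha(v')$ vanishes on a non--empty open subset of $SU(2)^2$. Such a set is Zariski dense in $\SL_2(\C)^2$, which completes Step~2.

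\emph{Step 3: conclusion.}
Let $\iota\colon F\to\Gamma$ be an isomorphism onto Sanov's group. By Step~1, the homomorphisms $\iota\phi$ and $\iota\phi'$ satisfy the hypotheses of Lemma~\ref{lem:arithmetic}. Therefore $\tr\iota(v)\neq\tr\iota(v')$, contrary to Step~2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:everywhere} assuming Theorem \ref{thm:technical}]
We may suppose that the sublink consists of the first two components. We will apply Lemma~\ref{lem:band} to $\psi_w$ for words $w$ in $x_1,x_2$ only. Deleting the other components, and killing $x_3,\dots,x_m$, then gives the data of Lemma~\ref{lem:band} for the sublink. Since boundary concordances restrict to sublinks, it suffices to treat $m=2$.

We claim that there are $k$ and $A,B,D\in U(k)$ such that $(A,B)$ and $(A,DBD^{-1})$ lie in $\Omega_k$ and
\begin{equation}\label{eq:differ}
\rho_L(A,B)<\rho_L(A,DBD^{-1}).
\end{equation}
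Suppose not. Interchanging the entries of a diagonal matrix $B\in U(2)$ gives
\[ \rho_L(a,b)+\rho_L(a',b')=\rho_L(a,b')+\rho_L(a',b)\]
whenever all four pairs lie in $\Omega_1$. Fixing a suitable $(a',b')$, we obtain functions $f,h$ with $\rho_L(a,b)=f(a)+h(b)$ on a subset of $\Omega_1$ of full measure. For almost all $(A,B)\in\Omega_k$, all pairs of eigenvalues $(a_i,b_j)$ lie in this subset. Conjugate $B$ so that it is diagonal in an eigenbasis of $A$. By Lemma~\ref{lem:regular} and additivity, we get $\rho_L(A,B)=\sum f(a_i)+\sum h(b_i)$. So the signatures of $L$ split, contrary to the hypothesis. This proves the claim.

Choose $c$ strictly between the two sides of (\ref{eq:differ}). By Lemma~\ref{lem:regular} there are open neighbourhoods $\mathcal{O}\subset R_k$ of $(A,B)$, and $\mathcal{U},\mathcal{V}\subset U(k)$ of $I$ and $D$, such that for $(A',B')\in\mathcal{O}$,
\[ \rho_L(A',EB'E^{-1})<c\ \mbox{ if }E\in\mathcal{U},\qquad \rho_L(A',EB'E^{-1})>c\ \mbox{ if }E\in\mathcal{V}.\]

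Let $N\geq1$. In a compact connected Lie group, the pairs of elements which generate a dense subgroup form a dense set \cite{Au34}. Apply this to $U(k)^N$. We obtain $\alpha_1,\dots,\alpha_N\in\mathcal{O}$ such that $(\alpha_1,\dots,\alpha_N)\colon F\to U(k)^N$ has dense image. So there are $w_1,\dots,w_N\in F$ with
\[ \alpha_j(w_j)\in\mathcal{V}\quad\mbox{and}\quad\alpha_j(w_i)\in\mathcal{U}\quad\mbox{for }i\neq j.\]
Let $L^{(i)}$ be the link which Lemma~\ref{lem:band} associates with $\psi_{w_i}$. By Theorem~\ref{thm:technical}, $\rho_{L^{(i)}}(\alpha)=\rho_L(\alpha\psi_{w_i})$ for generic $\alpha$. Hence, for $i\neq j$ and generic $\alpha$ near $\alpha_j$,
\[ \rho_{L^{(i)}}(\alpha)<c<\rho_{L^{(j)}}(\alpha).\]
On the other hand, Theorem~\ref{thm:technical} with $\varphi=\varphi'=\operatorname{id}$ shows that topologically boundary concordant links have generically equal signature functions. So $L^{(1)},\dots,L^{(N)}$ lie in different boundary concordance classes. They are smoothly concordant to $L$, and $N$ was arbitrary.
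\end{proof}

\begin{remark}
\begin{enumerate}
\item For the injectivity problem alone there is a small example. Let $L$ be the parallel of one trefoil. Then $L^{\psi_+}$ is a band sum of $L$ with one unknot. If these two links were boundary concordant, then the argument of Step~2 would apply with $g=0$, $\varphi=\psi_+$ and $\varphi'=\operatorname{id}$. It would give the false identity $Z+\kappa Z=Z$.
\item Band sums of boundary links, and the effect on Blanchfield forms of changing the free group, were studied by Cochran and Levine \cite{CL91} and by Cochran and Orr \cite{CO93,CO94} in their work on homology boundary links. Lemma~\ref{lem:band} is a construction of this kind, arranged so that the result is again a boundary link. Claim~3 in the proof of Lemma~\ref{lem:arithmetic} is an elementary case of Runge's method.
\item There is no conflict with \cite{Le94,Fr05,Le07}. These papers compare the signature functions of concordant links only up to a reparametrisation, or a similar equivalence. Our results show that this freedom is necessary. Note that $\psi_w$ induces an automorphism of every lower central quotient of $F$.
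\item The concordances of Lemma~\ref{lem:band} have free quotients when $m=2$. So Theorem~\ref{mainthm} also shows that being joined by a concordance with a free quotient is not a transitive relation on boundary links. We do not know whether the equivalence relation which it generates is concordance.
\item Our links are not slice. We make no claim about the narrower question of whether slice boundary links are boundary slice, for which see \cite{Fr05,CF13}.
\end{enumerate}
\end{remark}

\subsection{Proof of Theorem \ref{thm:technical}}

We keep the notation of the theorem. First we convert the exterior of $C$ into a bordism between the surgery manifolds.

\begin{lemma}\label{lem:W}
There is a compact connected oriented topological manifold $W$ with $\partial W=-M_L\sqcup M_{L'}$, and a homomorphism $\pi_1(W)\to F$ which restricts to $\varphi\circ\theta$ and $\varphi'\circ\theta'$, such that the following hold for $M=M_L$ and for $M=M_{L'}$.
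\begin{enumerate}
\item If $C$ is a concordance, then $H_*(W,M;\Z)=0$.
\item If $n=1$, then $H_i(W,M;\Z)=0$ for $i\leq1$, and $\chi(W,M)=2g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The normal circle bundle of $C_i$ is trivial, and we identify it with $C_i\times S^1$. The fibre $\mu_i$ is central in its fundamental group. Since $\Theta$ is an isomorphism on $H_1$, the element $\Theta(\mu_i)$ is non--trivial and is not a proper power. It therefore generates its own centraliser in $F$. Hence $\Theta$ maps $\pi_1(C_i\times S^1)$ into $\langle\Theta(\mu_i)\rangle$. After changing the trivialisation by a map $C_i\to S^1$, we may assume that $\Theta$ is trivial on $\pi_1(C_i\times\{1\})$. If $n=1$, the boundary curves of $C_i\times\{1\}$ are then null--homologous in $X_C$, and so in $Y_L$ and $Y_{L'}$. Thus they are the zero framed longitudes.

Cap off $C_i$ with two $(n+1)$--discs. The result bounds a manifold $N_i$, which we take to be $D^{n+1}\times[0,1]$ if $C_i\cong S^n\times[0,1]$, and a $3$--dimensional handlebody otherwise. Put
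\[ W:=X_C\cup\bigcup_{i=1}^2\,(N_i\times S^1),\]
glued along the $C_i\times S^1$. The products of the capping discs with $S^1$ complete $Y_L$ and $Y_{L'}$ to $M_L$ and $M_{L'}$. We extend $\Theta$ over $W$ by making it trivial on $\pi_1(N_i)$.

If $C$ is a concordance, then $H_*(X_C,Y_L;\Z)$ and $H_*(X_C,Y_{L'};\Z)$ vanish by Alexander duality. The pieces which we added are products, so the Mayer--Vietoris sequence gives (1).

Let $n=1$. Since $H_1(C_i;\Z)\to H_1(N_i;\Z)$ is onto, $H_1(W;\Z)$ is a quotient of $H_1(X_C;\Z)$. It is therefore generated by the meridians at either end, which gives the first part of (2). Finally, products with $S^1$ and closed $3$--manifolds have Euler characteristic zero, so
\[ \chi(W,M)=\chi(X_C)=\chi(S^3\times[0,1])-\chi(C)=2g.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:technical}]
By fact (a),
\begin{equation}\label{eq:defect}
\rho_{L'}(\alpha\varphi')-\rho_L(\alpha\varphi)=\sign_\alpha(W)-k\sign(W).
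\end{equation}
Let $d=(n+3)/2$. The twisted intersection form of $W$ has the same rank as the map $H_d(W;\C^k_\alpha)\to H_d(W,\partial W;\C^k_\alpha)$. This map factors through $H_d(W,M_L;\C^k_\alpha)$, so
\begin{equation}\label{eq:rank}
|\sign_\alpha(W)|\leq\dim H_d(W,M_L;\C^k_\alpha).
\end{equation}

Suppose that $C$ is a concordance. By Lemmas~\ref{lem:W} and~\ref{lem:generic}, the right hand side of (\ref{eq:rank}) vanishes for the trivial representation and for generic $\alpha$. Hence (\ref{eq:defect}) vanishes generically.

Now let $n=1$, so that $d=2$, and let $\alpha$ be trivial or generic. The same two lemmas give
\[ H_i(W,M_L;\C^k_\alpha)=H_i(W,M_{L'};\C^k_\alpha)=0\qquad\mbox{for }i=0,1.\]
Since $\alpha$ is unitary, Poincar\'e--Lefschetz duality gives
\[ \dim H_{4-i}(W,M_L;\C^k_\alpha)=\dim H_i(W,M_{L'};\C^k_\alpha).\]
So $H_*(W,M_L;\C^k_\alpha)$ is concentrated in degree two, where its dimension is $k\chi(W,M_L)=2gk$. By (\ref{eq:rank}), each of the two terms on the right of (\ref{eq:defect}) has absolute value at most $2gk$. This proves Theorem~\ref{thm:technical}, and with it Theorems~\ref{mainthm} and~\ref{thm:everywhere}.
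\end{proof}

\begin{thebibliography}{APS75}

\bibitem[APS75]{APS75} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975).

\bibitem[Au34]{Au34} H.~Auerbach, \emph{Sur les groupes lin\'eaires born\'es III}, Studia Math. 5 (1934).

\bibitem[CS80]{CS80} S.~Cappell and J.~Shaneson, \emph{Link cobordism}, Comment. Math. Helv. 55 (1980).

\bibitem[CF13]{CF13} J.~C. Cha and S.~Friedl, \emph{Twisted torsion invariants and link concordance}, Forum Math. 25 (2013).

\bibitem[CL91]{CL91} T.~Cochran and J.~Levine, \emph{Homology boundary links and the Andrews--Curtis conjecture}, Topology 30 (1991).

\bibitem[CO93]{CO93} T.~Cochran and K.~Orr, \emph{Not all links are concordant to boundary links}, Ann. of Math. 138 (1993).

\bibitem[CO94]{CO94} T.~Cochran and K.~Orr, \emph{Homology boundary links and Blanchfield forms: concordance classification and new tangle--theoretic constructions}, Topology 33 (1994).

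\bibitem[FQ90]{FQ90} M.~Freedman and F.~Quinn, \emph{Topology of 4--manifolds}, Princeton University Press, 1990.

\bibitem[Fr05]{Fr05} S.~Friedl, \emph{Link concordance, boundary link concordance and eta--invariants}, Math. Proc. Cambridge Philos. Soc. 138 (2005).

\bibitem[FP14]{FP14} S.~Friedl and M.~Powell, \emph{Cobordisms to weakly splittable links}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem[Gu72]{Gu72} M.~Guti\'errez, \emph{Boundary links and an unlinking theorem}, Trans. Amer. Math. Soc. 171 (1972).

\bibitem[Ha08]{Ha08} S.~Harvey, \emph{Homology cobordism invariants and the Cochran--Orr--Teichner filtration of the link concordance group}, Geom. Topol. 12 (2008).

\bibitem[KS75]{KS75} R.~Kirby and L.~Siebenmann, \emph{Normal bundles for codimension 2 locally flat imbeddings}, Lecture Notes in Math. 438, Springer, 1975.

\bibitem[KS77]{KS77} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

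\bibitem[Ko87]{Ko87} K.~H. Ko, \emph{Seifert matrices and boundary link cobordisms}, Trans. Amer. Math. Soc. 299 (1987).

\bibitem[Le69]{Le69} J.~Levine, \emph{Knot cobordism groups in codimension two}, Comment. Math. Helv. 44 (1969).

\bibitem[Le94]{Le94} J.~Levine, \emph{Link invariants via the eta invariant}, Comment. Math. Helv. 69 (1994).

\bibitem[Le07]{Le07} J.~Levine, \emph{Concordance of boundary links}, J. Knot Theory Ramifications 16 (2007); arXiv:math/0306315.

\bibitem[Sh03]{Sh03} D.~Sheiham, \emph{Invariants of boundary link cobordism}, Mem. Amer. Math. Soc. 165 (2003); arXiv:math/0110249.

\bibitem[Sm66]{Sm66} N.~Smythe, \emph{Boundary links}, Topology Seminar (Wisconsin, 1965), Ann. of Math. Studies 60, 1966.

\bibitem[St65]{St65} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965).

\end{thebibliography}

\end{document}
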